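\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{facs}[theo]{Facts}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{const}[theo]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ex}[theo]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\TT}{\mathbb T}
\newcommand{\Pb}{\mathbf P}
\newcommand{\sT}{\mathsf T}
\newcommand{\sD}{\mathsf D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\Sha}{\mathrm{III}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
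\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title[The Hasse principle for degree four del Pezzo surfaces]{On the Hasse principle for degree four del Pezzo surfaces with a nontrivial Brauer class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a degree four del Pezzo surface over $\Q$ with $\Br(X)/\Br(\Q)\neq0$. We show that $X(\Q)$ is dense in the Brauer--Manin set, provided that $X$ satisfies an explicit Galois condition that holds outside a thin set. This includes the general diagonal surface with a nontrivial Brauer class. Neither Schinzel's hypothesis nor the finiteness of Tate--Shafarevich groups is assumed.
\end{abstract}

\maketitle

\section{Introduction}

A degree four del Pezzo surface is a smooth intersection $X$ of two quadrics in $\Pb^4$. When $X$ is defined over $\Q$, its rational points lie in the set $X(\A_\Q)^{\Br}$ of adelic points orthogonal to $\Br(X)$. Colliot-Th\'el\`ene and Sansuc conjectured that they are dense there. Salberger and Skorobogatov \cite{SSk} proved this when $X(\Q)\neq\emptyset$. Thus the open question is whether $X(\A_\Q)^{\Br}\neq\emptyset$ forces a rational point to exist.

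Jahnel and Schindler \cite{JS} studied the surfaces with $\Br(X)/\Br(\Q)\cong\Z/2\Z$. In their terminology, a Brauer class \emph{works} at a place if its evaluation there is non-constant. They showed that it may work at any prescribed finite set of places. Their surfaces have a rational point by construction. The goal of this paper is to prove the existence of a rational point on the general surface with such a Brauer group, whenever there is no obstruction.

Suppose that $X$ has an adelic point and that $\Br(X)/\Br(\Q)\ne0$. Then $X$ may be given by a single equation
\begin{equation}\label{X}
Q(x)=w^2,\qquad x\in\Q^3,\quad w\in K,
\end{equation}
with values in a quadratic \'etale algebra $K=\Q[T]/(T^2-m)$. Here $Q$ is a ternary quadratic form over $K$, and $-\det Q$ equals, up to a square, a number $D\in\Q^*$ that is not a square in $\Q(\sqrt m)$; see Lemma~\ref{normal}. The case $K=\Q\times\Q$ is that of the surfaces of Birch and Swinnerton-Dyer type considered in \cite{JS}.

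Let $Q_1,Q_2$ be the two conjugates of $Q$. The conics $Q_i=0$ meet in four points $\Pi_1,\dots,\Pi_4$. We put $N_1=\Q(\sqrt m,\sqrt D,\Pi_1,\dots,\Pi_4)$.

\begin{defi}\label{gen}
The surface (\ref{X}) is \emph{general} if the points $\Pi_j$ form one Galois orbit and no root $\theta$ of the cubic $\det(Q_1-\theta Q_2)$ is a square in $N_1$.
\end{defi}

Our main result is the following.

\begin{theo}\label{main}
Let $X$ be a general surface of the form (\ref{X}). Then $X(\Q)$ is dense in $X(\A_\Q)^{\Br}$. In particular, the Brauer--Manin obstruction is the only obstruction to the Hasse principle on $X$.
\end{theo}

\begin{coro}\label{cor}
Let $X$ be general and have an adelic point. Then $\Br(X)/\Br(\Q)$ has order two. If its generator works at some place, then $X(\Q)\ne\emptyset$. Otherwise, $X(\Q)\neq\emptyset$ if and only if the constant local invariants of the generator add up to zero.
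\end{coro}

\begin{ex}
Consider the diagonal surface
$$w_1^2=a_0x_0^2+a_1x_1^2+a_2x_2^2,\qquad w_2^2=b_0x_0^2+b_1x_1^2+b_2x_2^2,$$
where $D=-a_0a_1a_2$ is a non-square and agrees with $-b_0b_1b_2$ up to a square. Let $(m_0,m_1,m_2)$ be the vector product of $(a_i)$ and $(b_i)$. The surface is general if $m_0m_2$ and $m_1m_2$ are independent modulo squares and no $a_ib_i$ lies in the group of square classes generated by these two numbers and $D$. For instance, this holds for $(a_i)=(1,2,3)$ and $(b_i)=(5,14,105)$.

Galois groups can only shrink under specialization. Hence, by Hilbert's irreducibility theorem, the non-general surfaces form a thin set. This is true among the diagonal surfaces above, among those with $K=\Q\times\Q$, and among all surfaces (\ref{X}).
\end{ex}

Surfaces with a conic bundle structure are covered by work of Colliot-Th\'el\`ene, Sansuc, Swinnerton-Dyer and Salberger; see the account in \cite{CS}. In Picard rank one, the earlier results rest on Swinnerton-Dyer's method of descent in a pencil of genus one curves. Those of Bender and Swinnerton-Dyer \cite{BeS}, Wittenberg \cite{Wi}, and V\'arilly-Alvarado and Viray \cite{VAV} assume both Schinzel's hypothesis and the finiteness of Tate--Shafarevich groups. Morgan and Skorobogatov \cite{MS} assume only the latter, for Jacobians of genus two. Recently, Colliot-Th\'el\`ene and Skorobogatov \cite{CS} gave the first unconditional cases. They treat special families carrying a pencil all of whose singular fibres are rational, using the Green--Tao--Ziegler theorem and the $2$-converse theorem over $\Q$ announced by OpenAI \cite{OA}.

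Our proof starts from the net of genus one curves of \cite{BeS}. There are three difficulties. First, the Brauer class is not vertical, so it contributes a Selmer element that a first descent cannot remove. We remove it by a second descent, carried out in the family. For quadratic twist families, a second descent was introduced into the method by Harpaz \cite{Ha}.

Second, we need prime values of polynomials of large degree. By the theorems of Amer, Brumer and Springer, it suffices to find a point of odd degree on $X$. We therefore look for the prime values in a totally real field of odd degree, found by averaging over binary forms. This is in the spirit of Salberger's device for zero-cycles \cite{Sa} and of Schinzel's hypothesis on average \cite{SSo}.

Third, we have to produce points over that field. This is our second main result. For the $2$-isogenous curves
\begin{equation}\label{E}
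E\colon y^2=x(x^2+2ax+b),\qquad E'\colon y^2=x(x^2-4ax+4r),\qquad r=a^2-b,
\end{equation}
over a number field $F$, let $\Sel,\Sel'\subset F^*/F^{*2}$ be the Selmer groups of the isogenies $\phi\colon E\to E'$ and $\phi'\colon E'\to E$. Let $\Sel_\circ$ and $\Sel'_\circ$ be the kernels of the Cassels--Tate pairing on these two groups.

\begin{theo}\label{conv}
Let $F\ne\Q$ be totally real of odd degree, and let $E$ be modular. Assume that there are
\begin{enumerate}
\item[i)] two odd primes at which $a$ is integral and $(\ord b,\ord r)$ equals $(0,1)$ and $(1,0)$, respectively;
\item[ii)] an odd prime $q_0$, unramified over $\Q$, at which $b$ and $r$ are non-squares and $E$ is a ramified quadratic twist of a curve with good reduction.
\end{enumerate}
If $\dim\Sel_\circ+\dim\Sel'_\circ\le3$, then $\Sel_\circ$ and $\Sel'_\circ$ are the images of $E'(F)$ and $E(F)$.
\end{theo}

The analogous statement over $\Q$ follows from \cite{OA}, which we do not use. We reduce Heegner points to coefficients of ternary theta series, following Gross \cite{Gr}, and view these modulo $2$ as forms of integral weight, following Ono and Skinner \cite{OS}. The leading Kummer class of a Heegner point then depends only on Frobenius elements. We show that this is compatible with the local conditions only if a specified twist has a point of infinite order.

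\begin{rem}
We do not prove the conjecture for all $X$. The surfaces with trivial Brauer group are not treated, nor are the non-general ones, which include those with Brauer group of order four.
\end{rem}

\section{A family of genus one curves}

In this section we construct a family of hyperplane sections of $X$ on which the Cassels--Tate pairing is given by explicit functions. We write $\equiv$ for equality up to squares, and we write Hilbert symbols additively.

Consider the curves (\ref{E}) and put $\mu=(0,0)\in E$. For a place $\nu$, let $L_\nu$ and $L'_\nu$ be the images of $E'(F_\nu)$ and $E(F_\nu)$ in $F_\nu^*/F_\nu^{*2}$ under the $x$-coordinate. These are the local conditions defining $\Sel$ and $\Sel'$.

\begin{facs}\label{facts}
a) The groups $L_\nu$ and $L'_\nu$ are exact annihilators for the Hilbert symbol. At an odd place of good reduction, both consist of the units. If $\nu$ is odd, $a$ is integral and $(\ord b,\ord r)=(0,1)$, then $L'_\nu=1$. For $(\ord b,\ord r)=(1,0)$, one has $L_\nu=1$.

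b) The pairings on $\Sel$ and $\Sel'$ are alternating. Their kernels $\Sel_\circ\ni r$ and $\Sel'_\circ\ni b$ are the images of the $2$-Selmer groups of $E'$ and $E$.

c) Let $Y$ be an everywhere locally soluble torsor under $E$. Let $h\in F(Y)^*$ have divisor twice a divisor of class $\mu$. For $\xi\in\Sel$ and local points $P_\nu$,
$$\langle Y,\xi\rangle=\sum_\nu(\xi,h(P_\nu))_\nu,$$
and each term is independent of $P_\nu$.
\end{facs}

\begin{proof}
Parts a) and b) are the classical first and second descent \cite{Ca}. Part c) is the definition of the pairing via the Brauer group of $Y$ \cite[\S12]{PS}.
\end{proof}

The torsor attached to $\xi$ is $Y_\xi\colon \xi y^2=(\xi z^2-2a)^2-4b$. If $b$ is the norm of $\fb=u+v\sqrt\xi$, then c) applies to the tangent line
$$h_\xi=u(\xi z^2-2a)-\xi vy-2b$$
of the underlying conic. When $r=0\neq b$, the normalization of $Y_\xi$ is given by $y=zy_1$ and $y_1^2=\xi z^2-4a$. On it,
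\begin{equation}\label{node}
4\fb\, h_\xi=\big(\fb\,(y_1-\sqrt\xi z)+a(y_1+\sqrt\xi z)\big)^2 .
\end{equation}
The same applies to $E'$, with $(a,b,r)$ replaced by $(-2a,4r,4b)$. We then write $Y'_\xi$ and $h'_\xi$.

\begin{lem}\label{normal}
If $X$ has an adelic point and $\Br(X)/\Br(\Q)\ne0$, then $X$ has the form (\ref{X}). For a general surface (\ref{X}) with an adelic point, $\Br(X)/\Br(\Q)$ has order two.
\end{lem}

\begin{proof}
By \cite[\S3, Theorem 3.4]{VAV}, there is a Galois stable pair of singular quadrics in the pencil with a common non-square discriminant $D\in\Q^*$. Splitting off the span of their vertices gives (\ref{X}). The other singular quadrics are $Q_1-\theta Q_2-w_1^2+\theta w_2^2$. Over $N_1$, their discriminants are $\equiv\theta$. In the general case, they are therefore neither $\equiv1$ nor $\equiv D$. They cannot be three equal rational classes either, because the product of all five discriminants is a square. The second assertion now follows from \cite[Proposition 3.3 and Theorem 3.4]{VAV}.
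\end{proof}

From now on, $X$ is general and has an adelic point.

\begin{const}
For a line $\ell$ in the $x$-plane, let $C_\ell\subset X$ be its preimage. Geometrically, it is given by $w_i^2=q_i$, where $q_i=Q_i|_\ell$. Write
$$\operatorname{disc}(\lambda q_1+q_2)=d_1\lambda^2-2a\lambda+d_2,\qquad b=d_1d_2,\qquad r=a^2-b.$$
The determinant of the pencil of quadrics through $C_\ell$ is a constant times $\lambda\operatorname{disc}(\lambda q_1+q_2)$. Hence the Jacobian of $C_\ell$ is the curve $E$ of (\ref{E}), after multiplying $a$ by a fixed rational constant and $b,r$ by its square. The class of $C_\ell$ is killed by $4$. Moreover, $r$ is a constant times the resultant of $q_1$ and $q_2$, hence a constant times $\prod_j\ell(\Pi_j)$.

Let $Z\subset\Pb^3_K$ be the quadric surface $Q(x)=w^2$, where now $x\in K^3$. It has $K$-points by the Hasse--Minkowski theorem. Inverting the projection from a sufficiently general one gives a parametrization $s\mapsto(x(s),w(s))$ by quadratic forms in $s\in K^3=\Q^6$. Let $(x_i,w_i^0)$, for $i=1,2$, be the conjugates of this point. Over $\overline\Q$, they depend on two disjoint triples of variables. Let $\ell_s$ be the line through $x_1$ and $x_2$, with the rational basis given by the two components of $x(s)$. We write $C_s=C_{\ell_s}$. Then $a,d_1,d_2$ are forms of degree $8$ in $s$.

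Let $B_i$ be the bilinear form of $Q_i$, and let $x_0$ be a coordinate. Put
$$\tau_i=B_i(x_i,x)-w_i^0w_i,\qquad h=\tau_1\tau_2/x_0^2 .$$
On $C_s$, the form $\tau_i$ cuts out twice a fibre of the map to the conic $w_i^2=q_i$. These two fibres differ by $\mu$. So Fact~\ref{facts}.c) applies to $h$. On $X$, the divisor of $\tau_1\tau_2$ is a norm from $\Q(\sqrt D)$, since $\tau_i$ is a tangent plane to a quadric of discriminant $D$. Therefore
\begin{equation}\label{alpha}
(D,h)\in\Br(X).
\end{equation}
\end{const}

Over $N_1$, we may identify $(N_1^3,Q_i)$ with the space of binary quadratic forms, equipped with the discriminant. Then $\Pi_j$ becomes $e_{ij}$ times a square, for some $e_{ij}\in N_1^*$. Thus $B_i(\Pi_j,\Pi_k)\equiv-2e_{ij}e_{ik}$. The root $\theta_{jk}$ for which $Q_1-\theta_{jk}Q_2$ vanishes on the line $\Pi_j\Pi_k$ therefore satisfies
\begin{equation}\label{theta}
\theta_{jk}=B_1(\Pi_j,\Pi_k)/B_2(\Pi_j,\Pi_k)\equiv e_{1j}e_{2j}e_{1k}e_{2k}.
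\end{equation}
Choose a linear form $\eta_j$ vanishing at $\Pi_j$, and put $c_j(s)=\eta_j(x_1)\eta_j(x_2)$.

\begin{lem}\label{div}
a) Each $d_i$ is a product of two conjugate absolutely irreducible forms with field of definition $\Q(\sqrt m,\sqrt D)$. Each $\ell_s(\Pi_j)$ is absolutely irreducible. These eight forms are pairwise non-proportional.

b) The function $c_j$ is geometrically a non-square on $\ell_s(\Pi_j)=0$.

c) Outside a subset of codimension two in the $s$-space, $C_s$ is a reduced curve with a geometrically integral component defined over the residue field.
\end{lem}

\begin{proof}
a) As a binary form, $x_1$ has square discriminant. So $x_1=vv'$, where the coefficients of the linear forms $v,v'$ are linear in the first triple of variables. They are the parameters of the two rulings of $Z$, which are interchanged by $\sqrt D\mapsto-\sqrt D$. Now $d_1$ is a constant times the resultant of $x_1$ and $x_2$, that is, $x_2(v)x_2(v')$. Here $x(v)$ denotes the value of $x$ at the zero of $v$.

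When the first triple is generic, $x_2(v)$ and $\ell_s(\Pi_j)$ define smooth plane sections of the second quadric that avoid the centre of projection. These pull back to irreducible conics. Neither form has a factor depending on the first triple only. This gives irreducibility, and the forms are distinct because they come from distinct curves in the dual plane or from distinct rulings.

b) Fix a general line $\ell$ through $\Pi_j$ and the second triple, and let the first triple run through the conic on which $x_1\in\ell$. This conic passes through the two base points of the parametrization. At these points, $\eta_j(x_1)$ has simple zeros.

c) The generic curve with $r=0$ is irreducible with one node. The generic curve with $d_i=0$ has two components. They lie over the two lines of the conic $w_i^2=q_i$, and $(x_i,w_i^0)$ singles out one of them.
\end{proof}

By a), $b(s)$ is a constant times a norm from $\Q(\sqrt D)[s]$. If $D\in\Sel$ for one rational value of $s$, then $(D,b(s))$ is locally trivial by Fact~\ref{facts}.a), so the constant is a norm. In this case we fix $\fb\in\Q(\sqrt D)[s]$ of norm $b$, and obtain $h_D$ on the whole family $Y_D$.

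Similarly, a quadratic subfield $\Q(\sqrt\xi)$ of $\Q(\Pi_1)$ corresponds to a Galois stable partition of the four points into two pairs. Let $\{\Pi_j,\Pi_k\}$ be one of them and put $\theta_\xi=\theta_{jk}$. If $\xi\in\Sel'$ for one rational value of $s$, then $4r$ is the norm of $\kappa_\xi\ell_s(\Pi_j)\ell_s(\Pi_k)$ for a constant $\kappa_\xi$. This defines $h'_\xi$ on the family $Y'_\xi$.

\begin{lem}\label{red}
Over $N_1$, the following hold.

a) On the generic fibres over $\ell_s(\Pi_j)=0$, one has $h\equiv c_j$ and $h_D\equiv\kappa e_{1j}e_{2j}c_j$. The constant $\kappa$ is independent of $j$.

b) On the generic fibre over a component of $d_i=0$, one has $h'_\xi\equiv\kappa_\xi e_{ij}e_{ik}$.
\end{lem}

\begin{proof}
a) On $\ell_s$, both $q_i$ are divisible by $\eta=\eta_j$. Using $w_i^2=q_i$, one finds
$$2\,\eta(x)\,\eta(x_i)\,\tau_i=\big(\eta(x_i)w_i-w_i^0\eta(x)\big)^2 .$$
This gives $h\equiv c_j$. By (\ref{node}), $h_D\equiv\fb$. Further, $\fb$ is a constant times the product of one factor of $d_1$ and one factor of $d_2$. Write $\Pi_j=\lambda_1x_1+\lambda_2x_2$. As $x_1(v)=0$, we have $\lambda_2x_2(v)=\Pi_j(v)\equiv e_{1j}$. Likewise, the factor of $d_2$ is $\equiv\lambda_1e_{2j}$. Finally, $\lambda_1\lambda_2\equiv-c_j$.

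b) Here $\ell_s$ is tangent to $Q_i=0$. Hence its equation is a multiple of $x\mapsto x(v)$ for some $v$, and $\ell_s(\Pi_j)\ell_s(\Pi_k)\equiv e_{ij}e_{ik}$. Now apply (\ref{node}).
\end{proof}

\begin{lem}\label{two}
For each of the following conditions, there are infinitely many primes $p$ and lines $\ell$ over $\Q_p$ that satisfy it and for which $C_\ell$ is smooth and has a $\Q_p$-point.

a) Condition ii) of Theorem~\ref{conv} holds at $p$.

b) $E$ has good reduction, and Frobenius has order $8$ on $E[3]$.
\end{lem}

\begin{proof}
a) Let $\ell_0$ be the tangent to $Q_1=0$ at $\Pi_1$. In the dual plane, the curves $b=0$ and $r=0$ are smooth and simply tangent at $\ell_0$. Since $a^2=b+r$, the functions $a$ and $r$ are local coordinates there. Let $p$ be large and split in a field over which $\ell_0$ and the two components of $C_{\ell_0}$ are defined. Then $C_\ell(\Q_p)\neq\emptyset$ for every $\ell$ reducing to $\ell_0$. Choose such an $\ell$ with $a=pa_0$ and $r=p^2r_0$, where $r_0$ and $a_0^2-r_0$ are non-residues.

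b) A general pencil of lines gives an elliptic surface whose singular fibres have types $I_1$ and $I_2$. Its geometric monodromy on $E[3]$ contains transvections. It is also irreducible. Otherwise, a $3$-isogenous surface would have fibres $I_3$ and $I_6$ instead, whereas isogenies preserve the Euler number. Thus the arithmetic monodromy is $\GL_2(\F_3)$, and Chebotarev's theorem applies.
\end{proof}

\section{Heegner points modulo two}

This section proves Theorem~\ref{conv}. Apart from Facts~\ref{facts}, it is independent of the previous one.

If the sum of the dimensions is $2$, then both groups come from torsion points. Suppose that it is $3$. The images of $E(F)$ and $E'(F)$ have total dimension $2+\operatorname{rk}E(F)$. So it suffices to find a point of infinite order. The $2$-Selmer group of $E$ has dimension $\dim\Sel-1+\dim\Sel'_\circ$, which is even. Hence the $2^\infty$-Selmer corank is odd. By the $2$-parity theorem for curves with a $2$-isogeny \cite{DD}, the root number of $E$ is $-1$.

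\subsection{A family of twists}
We use the theorem of Friedberg and Hoffstein \cite[Theorem B]{FH}. Among the quadratic twists with prescribed behaviour at a finite set of places, including the bad and infinite ones, it provides one whose $L$-function vanishes at $1$ to order $0$ or $1$, according to the sign.

Choose a totally positive $n_0$ with the following properties. The element $-n_0$ is a square above $2$ and at all bad primes except $q_0$. One has $\ord_{q_0}n_0=1$, and $n_0$ has odd order at some good odd prime $\mathfrak r$. Finally, the twist $A=E^{(-n_0)}$ has $L(A,1)\neq0$. This is possible since $[F:\Q]$ is odd, so that $E$ has sign $-1$ over $F(\sqrt{-n_0})$. The curve $A$ has good reduction at $q_0$, and $A(F)$ is finite \cite[Theorem A]{Zh}.

Let $S\not\ni q_0$ be a finite set of places such that the ring $O_S$ of $S$-integers is principal. We include the infinite places, the divisors of $2$ and of the different, the bad primes of $A$, and all primes other than $q_0$ at which $n_0$ is not a unit. Put
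$$\cN=\{n\in O_S\setminus\{0\}: n/n_0\text{ is a square at all places of }S\}.$$
For $n\in\cN$, let $K_n=F(\sqrt{-n})$ and $A_n=A^{(-n)}$. Thus $A_{n_0}=E$, and every $A_n$ has sign $-1$. Let $R(n)$ be the set of primes outside $S$ at which $n$ has odd order.

Let $B$ be the quaternion algebra over $F$ that is split at one real place and at all finite places, and at no others. Put $G=B^*/F^*$. We consider the Shimura curve of $G$ at a level $U$ that is maximal outside $S$ and small enough for all arithmetic stabilizers to be trivial. Let $f$ be an $F$-morphism from this curve to $A$. Let $\varphi$ be a $U$-invariant, integer valued Schwartz function on the trace zero part of $B\otimes\A_f$. Outside $S$, we take the characteristic function of the integral elements. At $S$, we require the norms on the support to be $\equiv n_0$.

For $n\in\cN$, choose $x\in B$ with $x^2=-n$. Let $T\subset G$ be the torus defined by $F(x)$, and let $z_x$ be a fixed point of $T$. The CM cycle
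$$Z(n)=\sum_{g\in T(F)\backslash G(\A_f)/U}\varphi(g^{-1}xg)\,[z_x,g]$$
is defined over $K_n$. Let $P_n\in A_n(F)$ be the difference of $f(Z(n))$ and its conjugate. Its sign will not matter.

\begin{lem}
One may choose $U$, $f$ and $\varphi$ such that some $P_n$ has infinite order.
\end{lem}

\begin{proof}
Choose $n$ with $L'(A_n,1)\ne0$. At every finite place, either $K_n$ is split or the representation attached to $A$ is a principal series. The Gross--Zagier formula \cite[Theorem 1.2]{YZZ} therefore gives a parametrization $f$ and a point $[z_x,g]$ whose $T(\A_f)$-orbit has non-torsion sum under $f$. An unramified representation is spanned by the translates of its spherical vector. So, after changing $g$, we may suppose that $f$ has maximal level outside $S$.

Choose such a $g$ whose conductor $\mathfrak c$ outside $S$ is minimal. Scale $x$ so that $O_S[x]$ has conductor $\mathfrak c$. At $S$, let $\varphi$ be the characteristic function of the $U_S$-orbit of $g_S^{-1}xg_S$, multiplied by scalars close to $1$. Then $Z(n)$ is the sum of the orbit of $[z_x,g]$ and orbits of smaller conductor. Hence $f(Z(n))$ has infinite order. As $A(F)$ is finite, so has $P_n$.
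\end{proof}

\begin{lem}\label{iwa}
In a suitable basis $e_1,e_2$ of the $2$-adic Tate module of $A_n$, with $e_1$ reducing to $\mu$, the image of Galois is the group of all matrices that are upper triangular modulo $2$. In particular, $A_n(F)[2^\infty]=\langle\mu\rangle$.
\end{lem}

\begin{proof}
By Tate's uniformization, the inertia groups at the two primes in i) provide $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. These generate $\Gamma_0(2)$. The determinant is surjective since $[F:\Q]$ is odd.
\end{proof}

Put $M=A[2]=A_n[2]$, and let $\delta_n\colon A_n(F)\to H^1(F,M)$ be the Kummer map. Let $k$ be maximal such that $P_n\in2^kA_n(F)$ for all $n$. Replacing $f$ by $2f$, we may assume that $k\geq1$. Define
$$z_n=\delta_n(2^{-k}P_n)\in H^1(F,M)/\langle\delta_n\mu\rangle .$$
Not all $z_n$ are zero.

\subsection{The dependence on Frobenius elements}
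Let $\ell\notin S$ be a prime that does not divide $n$ and is inert in $K_n$. Consider a homomorphism $\pi_\ell\colon A_n(\F_\ell)\to\Z/2^{k+1}\Z$, where $\F_\ell$ is the residue field. Modulo $2$, it is a linear form on $A_n(\F_\ell)/2=H^1_{\rm ur}(F_\ell,M)$ that kills $\delta_n\mu$. We call a finite set $L$ of such pairs $(\ell,\pi_\ell)$ a \emph{test set} for $n$. It defines a map $\pi_L$ from the classes unramified at $L$ to $\F_2^L$.

\begin{lem}\label{test}
Let $\cV\subset H^1(F,M)$ be a finite group of classes unramified at $\mathfrak r$. There is a test set for $n$ such that $\cV\cap\ker\pi_L\subset\langle\delta_n\mu\rangle$. Its primes may be chosen outside any finite set. They may also be chosen split in a given quadratic extension, if that is ramified at a prime where $A_n$, $K_n$ and $\cV$ are unramified.
\end{lem}

\begin{proof}
Let $z$ be a cocycle. Suppose that $\pi(z(g))=0$ whenever $g\in\Gal(\overline F/F)$ fixes a primitive linear form $\pi$ on the Tate module. We claim that the class of $z$ lies in $\langle\delta_n\mu\rangle$.

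The assumption shows that $z$ factors through the group of Lemma~\ref{iwa}. Its values on the two unipotent generators lie in $\langle e_1\rangle$ and $\langle e_2\rangle$, respectively. Its values on scalars are invariant, so they lie in $\langle e_1\rangle$. The same is true on $\operatorname{diag}(*,1)$, by assumption, and hence on $\operatorname{diag}(1,*)$. The latter values also lie in $\langle e_2\rangle$, so they vanish. Subtracting multiples of the coboundary of $e_2$ and of $\delta_n\mu\colon g\mapsto(g-1)e_1/2$, we make $z$ vanish on generators. This proves the claim.

For any other class in $\cV$, take $g$ and $\pi$ with $\pi(z(g))\neq0$. Multiplying $g$ by inertia elements, we arrange the conditions on $K_n$ and on the given quadratic extension. Now choose $\ell$ with Frobenius close to $g$. The $2$-part of $A_n(\F_\ell)$ is the group of Frobenius coinvariants of the Tate module, so $\pi$ induces the required $\pi_\ell$.
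\end{proof}

The trace $\sT$ and the determinant $\sD$ of $2\times2$ matrices satisfy, modulo $2$,
\begin{align}
\sT(g)\sT(h)&=\sT(gh)+\sD(h)\sT(gh^{-1}),\label{t1}\\
\sT(ghi)+\sT(gih)&=\sT(g)\sT(hi)+\sT(h)\sT(gi)+\sT(i)\sT(gh)+\sT(g)\sT(h)\sT(i).\label{t2}
\end{align}
Given such functions on a Galois group, we write $\sT_q$ and $\sD_q$ for their values at Frobenius. We define $\sT_\fa$ multiplicatively, by $\sT_{q^{e+1}}=\sT_q\sT_{q^e}+\sD_q\sT_{q^{e-1}}$.

\begin{prop}\label{hecke}
Let $n_1\in\cN$, and let $L$ be a test set for $n_1$ not containing $q_0$. There are
\begin{itemize}
\item a finite set $\Sigma\supset S\cup L$, whose further primes do not divide $n_0n_1$ and split in $F(\sqrt{n_0n_1})$;
\item a compact open group $H$ of squares in $\prod_{\nu\in\Sigma,\,\nu\nmid\infty}F_\nu^*$;
\item a finite commutative $\F_2$-algebra $\TT$, generated by the values of a continuous class function $\sT$ and a character $\sD$ on the Galois group unramified outside $\Sigma$, which satisfy (\ref{t1}) and (\ref{t2});
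\item a linear map $\lambda\colon\TT\to\F_2^L$,
\end{itemize}
with the following property, for integral ideals $\fa$ prime to $\Sigma$. If $\fa$ is the part outside $\Sigma$ of a totally positive $n\in n_1H$, then $\lambda(\sT_\fa)=\pi_L(z_n)$. If there is no such $n$, then $\lambda(\sT_\fa)=0$. The elements $\sT_\fa$, with $\fa$ prime to any given ideal, span $\TT$.
\end{prop}

\begin{proof}
\emph{First step: a form of weight $3/2$.} Fix $\ell\in L$. Let $B'$ be the totally definite quaternion algebra ramified at $\ell$ and at no other prime, and put $G'=B'^*/F^*$. Let $U'$ be obtained from $U$ by using the units of the maximal order at $\ell$. We recall the description of the supersingular points modulo $\ell$; see \cite[\S11]{Car} and \cite[\S3.1]{CV}. They form the set $G'(F)\backslash G'(\A_f)/U'$, equivariantly for the adeles away from $\ell$. They are defined over the quadratic extension of $\F_\ell$, and Frobenius acts as a uniformizer $\varpi$ of $B'_\ell$.

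Suppose that $n$ is a unit at $\ell$ and that $\ell$ is inert in $K_n$. Then the points of $Z(n)$ have supersingular reduction, and they all have the same component $g_\ell$. At infinite level away from $\ell$, let $[g']$ be the reduction of $[z_x,g_\ell]$. It is fixed by $T(F)$. Hence, away from $\ell$, the element $1+g'xg'^{-1}$ is a scalar multiple of an element of $B'$. Taking traces shows that $x'=g'xg'^{-1}$ lies in $B'$. So the reduction of $Z(n)$ is the analogous cycle for $x'$ on $G'$, with one of the two possible components at $\ell$.

The integral trace zero units of $B'_\ell$ have nonzero residues, and conjugation by $\varpi$ negates these. Let $\varphi'_\ell$ be the characteristic function of those whose residue lies in a fixed system of representatives modulo $\pm1$. Put $\varphi'=\varphi$ elsewhere. Let $\psi(g)\in\Z$ lift $\pi_\ell(f(g)-f(g\varpi))$. All trace zero elements of norm $n$ in $B'$ are conjugate. Unfolding therefore gives
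$$\sum_{g\in G'(F)\backslash G'(\A_f)/U'}\psi(g)\sum_{x'\in B',\ \operatorname{tr}x'=0,\ \Nm x'=n}\varphi'(g^{-1}x'g)=\pm\pi_\ell(P_n)=2^k\pi_\ell(z_n)$$
in $\Z/2^{k+1}\Z$. For all other $n\in F$, the sum is zero. These sums are the Fourier coefficients of a combination of ternary theta series. Divide it by $2^k$, and multiply it by the theta series of the form $y^2$ on $O_F$, which is $1$ modulo $2$. We obtain a holomorphic Hilbert modular form $\Theta_\ell$ of parallel weight two. Its coefficients are integers, and they reduce to $\pi_\ell(z_n)$ or to $0$. It is invariant under a congruence subgroup of $\SL_2(F)$ that is maximal outside $S\cup\{\ell\}$.

\emph{Second step: Hecke operators.} By Chevalley's theorem \cite{Ch}, every subgroup of finite index in $O_F^*$ contains the units that are $1$ modulo a suitable finite set of primes. These primes are supplied by Chebotarev's theorem. Working over $F(\sqrt{n_0n_1})$, we may take them of degree one and outside any finite set. Adding them to $S\cup L$, we obtain $\Sigma$ and a principal congruence subgroup $\mathcal K\subset\GL_2(\A_f)$, maximal outside $\Sigma$, with the following property. Every element of $\GL_2(F)^+\cap\mathcal K$ is a scalar times an element of $\SL_2(F)$ that fixes all $\Theta_\ell$.

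Thus $\Theta_\ell$ extends, by zero on the other connected components, to an adelic form of level $\mathcal K$. Put $H=\det\mathcal K_\Sigma$. Let $\TT_\Z$ be the ring generated by the Hecke operators $T_q$ and $\Nm(q)S_q$, for $q\notin\Sigma$, on the holomorphic forms of this weight and level. It is reduced and finite over $\Z$. Each eigensystem has a $2$-adic Galois representation unramified outside $\Sigma$; for cusp forms, see \cite{Ta}. By Chebotarev's theorem, the traces and determinants take values in $\TT_\Z\otimes\Z_2$. Put $\TT=\TT_\Z/2$. Every Frobenius class contains infinitely many primes, and $\sD_q=\sT_q^2+\sT_{q^2}$. This gives the spanning assertion.

Let $y$ be the finite idele that equals $n_1$ at $\Sigma$ and $1$ elsewhere. Map $t\in\TT_\Z$ to the Fourier coefficient of $t\Theta_\ell$ at $y$. For $t=T_\fa$, this is the coefficient of $\Theta_\ell$ at $y\fa$, up to the odd factor $\Nm\fa$. That is the $n$-th classical coefficient if $y\fa\in n\det\mathcal K$ for a totally positive $n$, and it is zero otherwise. The $T_\fa$ span a subgroup of odd index. Hence our map takes values in $\Z_{(2)}$. Its reduction is the $\ell$-component of $\lambda$.
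\end{proof}

We use the proposition through the following operation. Let $\mathcal G$ be a finite Galois group, unramified outside $\Sigma$, through which $\sT$, $\sD$ and the narrow ray class group of level $H$ factor. Suppose that $p^e$ exactly divides $n\in n_1H$, and let $p'$ be a new prime with the same Frobenius class in $\mathcal G$. There is a totally positive $\alpha\in H$ generating $p'/p$. Then $n'=n\alpha^e$ satisfies $\pi_L(z_{n'})=\pi_L(z_n)$. We say that $n'$ arises by \emph{replacing} $p$. If $e$ is odd and $s\notin\Sigma$ is another prime, we may prescribe whether $n'/n$ is a square at $s$. For this, multiply the Frobenius of $p$ by an inertia element at $s$.

\subsection{The leading classes are unramified}
Let $V\subset H^1(F,M)$ be the group of classes that are unramified outside $S$ and satisfy the Kummer conditions of $E$ at $S$. Call a prime outside $S$ \emph{split} or \emph{inert} according to its behaviour in $F(M)=F(\sqrt r)$. Since $q_0$ is inert, Hilbert reciprocity shows that $R(n)$ contains an odd number of inert primes.

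At $p\in R(n)$, inertia acts on the Tate module of $A_n$ through $-1$. Hence the local Kummer image is $\delta_n(A_n(F_p)[2])$, and $\delta_n(P)$ takes the value $P$ on a generator of tame inertia. In particular, an unramified class in it is zero. If $p$ is inert, the image is generated by $\delta_n\mu$. If $p$ is split and $u$ is a non-square unit, then
\begin{equation}\label{twist}
\delta_{nu}(P)=\delta_n(P)+u\otimes P .
\end{equation}
So the Kummer images for $n$ and $nu$ meet only in zero.

\begin{prop}\label{rigid}
Every $z_n$ has a unique representative in $V$. It is locally trivial at all primes of $R(n)$.
\end{prop}

\begin{proof}
Only the existence requires a proof. Let $\cV$ be defined like $V$, but with no condition at $R(n)$. Choose $L$ by Lemma~\ref{test}, and apply Proposition~\ref{hecke} with $n_1=n$. For an inert $p\in R(n)$, let $z^{(p)}$ be the representative of $z_n$ that is trivial at $p$. If $R(n)=\{p\}$, we are done.

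Suppose that $R(n)$ contains a split prime $s$. Replace $p$ by $p'$ in such a way that $n'/n$ is a non-square at $s$. Let $z'$ be the representative of $z_{n'}$ that is trivial at $p'$. Then $z'-z^{(p)}$ lies in $\cV\cap\ker\pi_L$ and is unramified at $p$. Hence it is zero. Thus $z^{(p)}$ lies in both Kummer images at $s$, so it is trivial at $s$. This holds for all $p$ and $s$. As $\delta_n\mu$ is nontrivial at $s$, all the $z^{(p)}$ coincide. Their common value is trivial on $R(n)$, and so it lies in $V$.

In the remaining case, $R(n)$ contains two inert primes $p$ and $q$. Let $\fa$ be the part of $n$ outside $\Sigma$. Then $\sT_\fa$ is a multiple of $\sT_p\sT_q$. By (\ref{t1}), it is a sum of elements $\sT_{s\fa'}$ with $s$ split and $s\nmid\fa'$. The previous case shows that $\pi_L(z_n)=\lambda(\sT_\fa)\in\pi_L(V)$. The choice of $L$ gives the claim.
\end{proof}

From now on, $z_n\in V$. Write $\bar z\in F^*/F^{*2}$ for the image of a class $z$ in $H^1(F,M/\langle\mu\rangle)$.

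The hypotheses of Theorem~\ref{conv} are symmetric in $E$ and $E'$. So all of the above applies to the points $\phi P_n$ on the isogenous curves $A'_n$, with an exponent $k'$. We claim that, for one of the two families, some $\bar z_n$ is nontrivial. Otherwise, $P_n\in2^k\phi'A'_n(F)$ for all $n$, whence $k'\ge k+1$. In the same way, $\phi P_n\in2^{k'}\phi A_n(F)$. Applying $\phi'$ gives $2P_n\in2^{k+2}A_n(F)$. Since $2A_n(F)$ has no $2$-torsion, $P_n\in2^{k+1}A_n(F)$, which is a contradiction. Interchanging the curves if necessary, we fix $n_1$ with $c:=\bar z_{n_1}\neq1$.

Reciprocity against $\delta_{n_0}\mu$ shows that the elements of $V$ are trivial at $q_0$. So they lie in the $2$-Selmer group of $E$, and $\bar V\subset\Sel'_\circ$. The latter group has dimension at most two and contains $b$, which is nontrivial at $q_0$. Therefore
\begin{equation}\label{Vbar}
\bar V=\langle c\rangle,\qquad c\notin\langle r\rangle .
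\end{equation}

\subsection{Completion of the proof}
We shall find $n\in n_0F^{*2}$ with $z_n\ne0$. Then $P_n\in E(F)$ has infinite order.

If $R(n_1)=\{q_0\}$, then $F(\sqrt{n_0n_1})$ is unramified and split at $S$. It is trivial since $O_S$ is principal, and we are done. Otherwise, Lemma~\ref{test} gives a test set $L$ for $n_0$ such that $\pi_L$ is injective on $V$ and $n_1/n_0$ is a square unit at $L$. Apply Proposition~\ref{hecke} to $n_1$ and $L$. We may view $\lambda$ as a map to $V$. Let $\bar\lambda\colon\TT\to\bar V$ be the induced map.

\begin{lem}\label{CT}
If $n\in n_1H$ and $R(n)$ has exactly two elements, then $\bar z_n$ is trivial.
\end{lem}

\begin{proof}
Write $R(n)=\{p,s\}$, with $p$ inert and $s$ split. Suppose that $z=z_n$ has $\bar z=c$. Then $c$ is trivial at $s$. By (\ref{Vbar}), all classes of $V$ take values in $\langle\mu\rangle$ at $s$. Poitou--Tate duality therefore gives a class $w$ that satisfies the conditions defining $V$ except at $s$, where it maps inertia onto $\langle\mu\rangle$.

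Write $w=\delta_n\mu+u\otimes P$ at $s$. We use the local quadratic forms of Poonen and Rains \cite{PR}. They refine the Tate pairing, vanish on the Kummer images, add up to zero on global classes, and are unchanged by quadratic twists \cite[Lemma 5.2]{KMR}. As $w$ is isotropic away from $s$, it is isotropic at $s$. So are $\delta_n\mu$ and $u\otimes P$. Hence these two are orthogonal, which means that $P\in\langle\mu\rangle$. By (\ref{twist}), we may replace $p$ by $p'$ so that $w=\delta_{n'}\mu$ at $s$. Reciprocity against $\delta_{n'}\mu$ then shows that $w$ is trivial at $p'$.

Thus, for all such $n'$, the class $w$ lies in the $2$-Selmer group of $A_{n'}$. The class $z=z_{n'}$ comes from a rational point. So their Cassels--Tate pairing $\langle z,w\rangle_{n'}$ vanishes. We contradict this by varying the pairing, as in \cite{Sm} and \cite{Mo}.

Choose cocycles for $z$ and $w$. The cup product is locally trivial, so $z\cup w=d\gamma$ for a cochain $\gamma$ with values in $\Z/2\Z$. Let $N/F$ be a finite Galois extension through which $\mathcal G$, $M$, $z$, $w$ and $\gamma$ factor. Take $p'$ unramified in $N$. By (\ref{Vbar}), there is an element $g$ acting trivially on $M$ with $c(g)\neq0$. Let $i$ be an inertia element at $s$ with $w(i)=\mu$. The commutator $\kappa=[g,i]$ is trivial in $\mathcal G$, on $M$, and in every abelian extension. Moreover,
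$$z(\kappa)=w(\kappa)=0,\qquad\gamma(\kappa)=e(z(g),w(i))+e(z(i),w(g))=1,$$
where $e$ is the Weil pairing. Let $\sigma$ be a Frobenius element of $p'$. Replace $p'$ by a prime $p''$ with Frobenius $\sigma\kappa$ in the compositum of $N$ and a large ray class field. We can then arrange that the quadratic character $\chi$ of $n''/n'$ is trivial at $S$, at $s$, and at the primes ramified in $N$. It is ramified exactly at $p'$ and $p''$.

We compute with the Weil pairing definition \cite[\S12.2]{PS}. Lift $z$ to a cochain $\tilde z$ with values in $A_{n'}[4]$, and write $d\tilde z\cup w=d\epsilon$. Choose local Kummer cocycles $\tilde z_\nu$ lifting $z$. Then
$$\langle z,w\rangle_{n'}=\sum_\nu\operatorname{inv}_\nu\big((\tilde z-\tilde z_\nu)\cup w-\epsilon\big).$$
Twisting by $\chi$ adds $\chi\cup z$ to $d\tilde z$, so it adds $\chi\cup\gamma$ to $\epsilon$. The local term is unchanged where $\chi$ is trivial. At the other places different from $p'$ and $p''$, it changes by an unramified class, hence by zero. At $p'$ and $p''$, we have $z=dP$ for one and the same $P\in M$, and we take for $\tilde z_\nu$ the coboundary of a half of $P$. The local term changes by the invariant of $\chi\cup(\gamma+P\cup w)$. This is the value of the unramified character $\gamma+P\cup w$ at Frobenius. The values at $\sigma$ and $\sigma\kappa$ differ by $\gamma(\kappa)=1$. Therefore $\langle z,w\rangle_{n''}\ne\langle z,w\rangle_{n'}$, a contradiction.
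\end{proof}

\begin{proof}[Proof of Theorem~\ref{conv}]
Let $I\subset\TT$ be the ideal generated by the values of $\sT$. By (\ref{t1}), $I^2$ is spanned by the elements $\sT(g)\sT(h)\sD(i)$. The sequence $\sT_{q^e}$ extends periodically to $e\in\Z$, and its term at $e=-2$ is $\sD_q^{-1}$. Hence every value of $\sD$ has the form $\sT_{q^{2j}}$. So $I^2$ is spanned by elements $\sT_\fa$, where $\fa$ has exactly two primes with odd exponent. Lemma~\ref{CT} gives $\bar\lambda(I^2)=0$.

Modulo $I^2$, the recursion gives $\sT_{q^{2j}}=\sD_q^j$ and $\sT_{q^{2j+1}}=(j+1)\sD_q^j\sT_q$. Since $\bar z_{n_1}$ is nontrivial, the part of $n_1$ outside $\Sigma$ has the form $p\fb^2$, and $\bar\lambda(\sT_p\sD_\fb)\ne0$. Also modulo $I^2$, identity (\ref{t2}) shows that $\sT$ factors through $\mathcal G^{\rm ab}$, and (\ref{t1}) gives $\sT(gh^2)=\sT(g)\sD(h)$. Thus $\sT_p\sD_\fb$ depends only on the image of $p\fb^2$ in $\mathcal G^{\rm ab}$.

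Now $n_1/n_0$ is a square at every place of $\Sigma$. Choose a $\Sigma$-integer $y$, prime to $q_0$, such that $n=n_0y^2$ is very close to $n_1$ at the finite places of $\Sigma$. The part of $n$ outside $\Sigma$ is $q_0(y)^2$. By Artin reciprocity, it has the same image in $\mathcal G^{\rm ab}$ as $p\fb^2$. Hence $\bar z_n=\bar z_{n_1}$ is nontrivial, as required.
\end{proof}

\section{Prime values in a totally real field}

The goal of this section is to provide a substitute for Schinzel's hypothesis. Let $g_1,\dots,g_l\in\Q[t]$ be irreducible and pairwise coprime. Let $S$ be a finite set of primes outside which they are integral, their leading coefficients are units, and so is the discriminant of their product. Let $N$ be a Galois number field containing their roots. Fix a prime number $n>\max(4,[N:\Q],2\sum\deg g_i)$.

For $p\in S$, fix $t_p\in\Q_p$ that is not a root of any $g_i$, and a neighbourhood $\Omega_p$ of $t_p$ in the unramified extension of degree $n$. Fix also a neighbourhood $\Omega_\infty$ of $\infty$ in $\Pb^1(\mathbb R)$. For a number field $F$, let $F(S)$ be the finite group of square classes having even order at all primes not above $S$.

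\begin{prop}\label{primes}
There are a totally real field $F$ of degree $n$, in which the primes of $S$ are inert, and a finite set $\cP$ of primes of $F$ of degree one, lying over distinct primes outside $S$ that split completely in $N$, with the following properties.

a) Every element of $F(S)$ that does not come from $\Q^*$ is a non-square at $2\dim F(S)$ or more primes of $\cP$.

b) Let $\cP_1,\dots,\cP_l$ be disjoint subsets of $\cP$. Then there is $t\in F$ that lies in every $\Omega_p$, has all its real conjugates in $\Omega_\infty$, and is such that the numerator of $g_i(t)$ outside $S$ equals $\fp_i\prod_{\fp\in\cP_i}\fp$, with a prime $\fp_i\notin\cP$.
\end{prop}

\begin{proof}
Choose $t_0\in\Z[1/S]$ and an $S$-unit $M$ such that $t_0+Mu\in\Omega_p$ for all integral $u$ and all $p\in S$. We arrange that the roots $\theta_i$ of $g_i(t_0+Mu)$ are non-integral at all places above $S$. We shall take $F=\Q(\alpha)$, where $\alpha$ is a root of a polynomial $P\in\Z[u]$ of degree $n$, and $t=t_0+M(\alpha+j)$ with a large integer $j$.

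\emph{First step: the fields.} Let $P$ run through the integral points of $H\cdot\mathcal B$, where $H\to\infty$ and $\mathcal B$ is a small box of polynomials of degree $n$ with distinct real roots. We require $P$ to be irreducible modulo the primes of $S$ and modulo all $p\le n\sum\deg g_i$. By the squarefree sieve of \cite{BSW}, the ring attached to the binary form $P$ is maximal for $\gg H^{n+1}$ of these. Almost all have Galois group $S_n$. By \cite{HSV}, the average of $\#\mathrm{Cl}(F)[2]$ is bounded when $P$ runs through the binary forms of odd degree $n$ with maximal ring, ordered by height. So there are $\gg H^{n+1}$ such polynomials $P$ for which $\dim F(S)$ is at most a constant.

\emph{Second step: the small primes.} We use the following consequence of the averaged Chebotarev theorem of Lemke Oliver and Smith \cite{LS}. Given $C$, there is $A\geq3$ such that, with $Y=(\log H)^A$, all but $O(H)$ Galois number fields of degree $\le C$ and discriminant $\le H^C$ satisfy
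$$\sum_{p\le Y}\rho(\mathrm{Frob}_p)=o(Y/\log Y)$$
for every nontrivial faithful irreducible character $\rho$.

Let $\xi\in F(S)$ not come from $\Q^*$, and let $\chi$ be its quadratic character. The primes of degree one that are inert in $F(\sqrt\xi)$ and lie over primes split in $N$ are counted by a positive multiple of the virtual character
$$\mathrm{Reg}_N\otimes(\mathrm{Ind}_F^\Q1-\mathrm{Ind}_F^\Q\chi).$$
The summand $\mathrm{Reg}_N$ contributes $\gg Y/\log Y$. We claim that every other irreducible constituent cuts out a field $N'$ containing $F$. If it does not, then the Galois group of $P$ over $N'$ contains $A_n$. The same holds over $NN'$, as $[N:\Q]<n$. This is impossible for a constituent of $\mathrm{Reg}_N\otimes(\mathrm{Ind}_F^\Q1-1)$. For a constituent of $\mathrm{Reg}_N\otimes\mathrm{Ind}_F^\Q\chi$, Frobenius reciprocity gives $\sqrt\xi\in FNN'$. By linear disjointness, $\xi$ then comes from $\Q^*$. This proves the claim.

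The fields $N'$ have bounded degree and discriminant $H^{O(1)}$. So only $O(H)$ fields $F$ are exceptional. Each arises from $O(H^2)$ polynomials, since a field of degree $n$ has $O_n(X^{2n})$ elements of absolute height at most $X$ \cite{Sch}. We discard these $o(H^{n+1})$ polynomials.

We also avoid the primes dividing the leading coefficient or the discriminant of $P$, and those modulo which a difference of two distinct roots of $P$ equals a difference of conjugates of the $\theta_i$. No such equality holds in $\overline\Q$, so there are $O(\log H)$ such primes. Hence every remaining $P$ admits a set $\cP$ of bounded size, consisting of primes of norm at most $Y$, that satisfies a).

Let $\mathfrak d_i$ be the denominator ideal of $\theta_i$ in $k_i=\Q(\theta_i)$. Put $\xi_i=P(\theta_i-j)$. The ideal $\xi_i\mathfrak d_i^n$ is integral and prime to $S$. Computing a resultant in two ways shows that its norm is the norm of the numerator of $g_i(t)$ outside $S$.

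Given the $\cP_i$, let $m$ be the square of the product of the primes below them. By the choices just made, there is a class $j_0$ modulo $m$ on which the part of $g_i(t)$ above $m$ is exactly $\prod_{\cP_i}\fp$, for all $i$. The part of $\xi_i$ above $m$ is then a fixed ideal $\fa_i$. Put $\fb_i=\fa_i\mathfrak d_i^{-n}$. It remains to find $j$ in this class such that every $\xi_i\fb_i^{-1}$ has a large prime norm. Both $m$ and the number of all possible data $(m,j_0,\fb_1,\dots,\fb_l)$, as $P$ varies, are at most $(\log H)^B$ for a constant $B$.

\emph{Third step: the large primes.} Put $z=(\log H)^{C'}$ and $J=z^{C''}$, with large constants $C'$ and $C''$. Fix one datum. For $\xi\in\fb_i$, let $f_i(\xi)=\log\Nm(\xi\fb_i^{-1})$ if this norm is a prime greater than $z$. Let
$$f_i^z(\xi)=\kappa_i^{-1}\prod_{\mathfrak q\mid p\le z}(1-1/\Nm\mathfrak q)^{-1}$$
if $\xi\fb_i^{-1}$ is prime to all $p\le z$. Here $\kappa_i$ is the residue of the zeta function of $k_i$. In all other cases, the two functions are zero. Both are $O(\log H)$. Define
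$$\Delta(P)=\sum_{\substack{J<j\le2J\\ j=j_0\bmod m}}\Big(\prod_if_i(\xi_i)-\prod_if_i^z(\xi_i)\Big).$$
We claim that, summing over all integral $P\in H\cdot\mathcal B$,
\begin{equation}\label{var}
\sum_P\Delta(P)^2\ll H^{n+1}J^2(\log H)^{2l+1}/z .
\end{equation}

Expand the square as a sum over pairs $(j,j')$. Apart from $O(J)$ pairs, which are negligible, the $2l$ numbers $\theta_i-j$ and $\theta_i-j'$ are pairwise non-conjugate. We change the $2l$ factors from $f$ to $f^z$ one at a time. Say that the factor at $\theta_i-j$ is to be changed.

Since $n\geq2\sum\deg g_i$, there are an integer $q\le J^{O(1)}$ and an additive map $\iota$ from $q\fb_i$ to the integral polynomials of degree at most $n$, with the following properties. The polynomial $\iota(\xi)$ has the value $\xi$ at $\theta_i-j$ and vanishes at the other $2l-1$ numbers. The norm of $\iota$ is at most $J^{O(1)}$. Indeed, take multiples of the product of the other minimal polynomials.

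Average over the shifts $P\mapsto P+\iota(\xi)$, with $\xi$ in a box of side $H/J^{O(1)}$. For a small enough box, the boundary of $H\cdot\mathcal B$ affects a proportion $O(1/J)$ of the terms. The other factors are unchanged. So we have to average $f_i-f_i^z$ over the points of a residue class modulo $q\fb_i$ in a box. The modulus is bounded by a power of $\log H$. Mitsui's prime number theorem (see \cite{Mi} and \cite{Kai}) applies to $f_i$, and the fundamental lemma of the sieve applies to $f_i^z$. Both save an arbitrary power of $\log H$. On a class prime to $q$, the two mean values are
$$\kappa_i^{-1}\prod_{\mathfrak q\mid q}(1-1/\Nm\mathfrak q)^{-1}$$
and the same product restricted to primes above $p\le z$. They differ by $O(\log H/z)$. On a class sharing with $q$ a prime above some $p\le z$, both functions vanish. The remaining classes share with $q$ a prime above some $p>z$. They occur for a proportion $O(\log q/z)$ of the $P$, as one sees by varying the constant coefficient. This proves (\ref{var}).

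Now let $P$ be as in the second step, with a datum that belongs to it. For $p\nmid m$, at most $n\sum\deg g_i$ classes $j$ modulo $p$ make some $\xi_i\mathfrak d_i^n$ share a factor with $p$. There are none if $p\in S$ or $p\le n\sum\deg g_i$. For large $C''$, the fundamental lemma gives
$$\sum_j\prod_if_i^z(\xi_i)\gg J/\big(m(\log z)^{O(1)}\big).$$
Take $C'>3B+2l+2$. By (\ref{var}), only $o(H^{n+1})$ polynomials have $|\Delta(P)|$ as large as half this bound for some datum. Any other $P$ from the second step satisfies b). The real condition holds because the conjugates of $\alpha$ are bounded and $j>J$.
\end{proof}

\section{Rational points on general surfaces}

We now prove Theorem~\ref{main}. Assume that $X$ is general and that $X(\A_\Q)^{\Br}\neq\emptyset$. We return to the notation of Section~2. Put $\varepsilon=1$ if $K$ is a field and $\varepsilon=0$ otherwise. Then $b(s)$ has $2-\varepsilon$ irreducible factors $b_i$ over $\Q$, namely $b$ itself, or $d_1$ and $d_2$. The form $r(s)$ is irreducible.

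\subsection{A first fibre and a line through it}
As $\Br(X)/\Br(\Q)$ is finite, the Brauer--Manin set contains all adelic points that are close to a given one at a large finite set of places. We may move these local points so that each lies on a smooth curve $C_s$ with a local parameter $s$. Indeed, take a general line $\ell$ through the image of the point. The conic $Q|_\ell=w^2$ then has local points over $K$, and a general one has the form $(x(s),w(s))$ with $\ell_s=\ell$. At two further primes, we impose the two conditions of Lemma~\ref{two}.

By Ekedahl's sieve \cite{Ek}, there is $s_0\in\Z^6$ that approximates these data projectively and, modulo every other prime, avoids the exceptional set of Lemma~\ref{div}.c). By the Weil bounds, $C_{s_0}$ is everywhere locally soluble, and it has an adelic point in $X(\A_\Q)^{\Br}$.

Let $\Sel_0$ and $\Sel'_0$ be the Selmer groups of this fibre. Let $U\subset\Sel'_0$ consist of the classes that are squares in $\Q(\Pi_1)$. Then $\dim U\le2$. The functions $h'_\xi$ are defined for $1\neq\xi\in U$, and $h_D$ is defined if $D\in\Sel_0$.

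Let $S_0$ be a finite set of places containing $\infty$, all small primes, all primes used so far, and those at which $b(s_0)$, $r(s_0)$ or any of the fixed data have bad reduction. By (\ref{alpha}),
\begin{equation}\label{BM}
\sum_{\nu\in S_0}(D,h(P_\nu))_\nu=0
\end{equation}
for suitable $P_\nu\in C_{s_0}(\Q_\nu)$. Let $N_0\supset N_1$ be a Galois number field containing the square roots of the $S_0$-units and of the constants $e_{ij}$, $\kappa$ and $\kappa_\xi$.

We restrict the family to a line $s=ts_0+s_1$. By Hilbert's irreducibility theorem and Lemma~\ref{div}, we may choose $s_1$ so that the eight geometric factors of $br$ become distinct irreducible polynomials over $N_0$. We may also assume that $c_j$ is a non-square in the field generated over $N_0$ by a root of $\ell_s(\Pi_j)$, and that the line meets $br=0$ only where the generic statements of Section~2 hold. In particular, for roots $t_b$ of $b$ and $t_r$ of $\ell_s(\Pi_1)$,
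\begin{equation}\label{const}
N_0\cap\Q(t_b)=\Q(\sqrt m,\sqrt D),\qquad N_0\cap\Q(t_r)=\Q(\Pi_1).
\end{equation}

Let $S_1\supset S_0$ be a finite set outside which this family over $\Pb^1$ has good models. For $\nu\in S_1$, choose $t_\nu$ very close to $\infty$. Local solubility, the groups $L_\nu$ and $L'_\nu$, and the local terms of the pairings are then those of the fibre $s_0$. At a place of any number field not above $S_1$, all fibres $C_t$ are locally soluble.

We call such a place of \emph{type $b$}, or of \emph{type $r$}, if $b(t)$, respectively $r(t)$, has order one there. Outside $S_0$, we shall meet only places of these two types and places of good reduction. At all of them, the following holds.

\medskip\noindent
$(*)$\quad\emph{If $\xi\in L_\nu$ has even order, then the local terms of $\langle C_t,\xi\rangle$ and $\langle Y_D,\xi\rangle$ vanish. The same holds for $\xi\in L'_\nu$ and the torsors $Y'$.}

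\medskip\noindent
Indeed, at a place of type $b$, the class $\xi\in L_\nu$ is trivial. At the others, the reduction of the torsor is geometrically integral and the function has nonzero reduction. So it takes a unit value at some local point. The second assertion is symmetric.

\subsection{Primes for the second descent}
We add primes $p$ outside $S_1$, together with parameters $t_p$. Two primes with the same Frobenius element on $N_0$ have a product that is a square at all places of $S_0$.

Let $\sigma\in\Gal(N_0/N_1)$. For $i=1,2$, Chebotarev's theorem gives a prime $p_i'$ with Frobenius $\sigma$ at which a factor of $d_i$ has a root. Make it of type $b$, and put $\beta'=p'_1p'_2$. By Lemma~\ref{red}.b) and (\ref{theta}), the two local terms of $\langle Y'_\xi,\beta'\rangle$ at these primes have a nonzero sum exactly when $\sigma$ moves $\sqrt{\theta_\xi}$. Since $X$ is general, such a $\sigma$ exists for every nontrivial $\xi\in U$. The product of the three roots $\theta$ is a square in $N_1$, so these sums are linear in $\xi$.

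If the pairing of the fibre $s_0$ is nondegenerate on $U$, put $W'=U$. Otherwise, it vanishes on $U$. Then choose $\dim U$ numbers $\beta'$ as above that define a basis of the dual of $U$. Let $W'$ be generated by $U$ and these numbers.

If $D\notin\Sel_0$, put $W=\langle m,D\rangle$. Suppose that $D\in\Sel_0$, and choose $\sigma\in\Gal(N_0/N_1)$ moving $\sqrt{\theta_{12}}$. For $j=1,2$, choose a prime $p_j$ with Frobenius $\sigma$ at which $\ell_s(\Pi_j)$ has a root where $c_j$ is a square. We also require the prime factors of the numbers $\beta'$ to be squares modulo $p_j$. This is compatible, since those factors may be taken unramified in all the other fields involved. Make $p_1$ and $p_2$ of type $r$. Put $\beta=p_1p_2$ and $W=\langle m,D,\beta\rangle$. By Lemma~\ref{red}.a) and (\ref{theta}),
\begin{equation}\label{beta}
\sum_{j=1,2}(\beta,h)_{p_j}=0,\qquad\sum_{j=1,2}(\beta,h_D)_{p_j}\ne0 .
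\end{equation}
By quadratic reciprocity, $\beta$ is a square at the prime factors of the $\beta'$.

\subsection{Primes for the first descent}
Let $S$ be the set of places at which a parameter has been chosen. Let $V$ be the group of square classes that lie in $L_\nu$ for $\nu\in S$ and have even order elsewhere. Define $V'$ in the same way, using $L'_\nu$. Then $W'\subset V'$. If $D\in\Sel_0$, then $D,\beta\in V$. Otherwise, $D\notin V$.

We shrink these groups by a standard use of reciprocity, which works over any number field. Add a set $\cP_b$ of primes of type $b$ and a disjoint set $\cP_r$ of primes of type $r$. Suppose that the residue symbols define surjections $V\to\F_2^{\cP_b}$ and $V'\to\F_2^{\cP_r}$. Then the new groups are the kernels of these two maps. Indeed, an element of the new group $V$ is a square at $\cP_b$. Hilbert reciprocity against the old group $V'$ shows that it has even order at $\cP_r$. The argument for $V'$ is symmetric.

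Suppose that $\xi\in V$ is a square in $\Q(t_b,\sqrt W)$. After multiplying it by $\beta$ if necessary, it is a square in $\Q(t_b)$. Then it is unramified outside $S_1$, so it lies in $\Sel_0$ and is an $S_0$-unit. By (\ref{const}), $\xi\in W$. In the same way, an element of $V'$ that is a square in $\Q(t_r,\sqrt{W'})$ lies in $W'$. Hence Chebotarev's theorem provides primes of type $b$ at which $W$ is trivial, and primes of type $r$ at which $W'$ is trivial, whose addition to $S$ yields
\begin{equation}\label{small}
V\subset W,\qquad V'=W'.
\end{equation}

Now apply Proposition~\ref{primes} to the polynomials $b_i$ and $r$, to the finite primes of $S$ with small neighbourhoods of the $t_\nu$, and to a field $N$ containing $\sqrt W$ and $\sqrt{W'}$. Form the groups $V$ and $V'$ over the resulting field $F$. Its degree $n$ is odd and the primes of $S$ are inert. So, by taking norms, the elements of these groups that come from $\Q^*$ are those in (\ref{small}). By part a) of the proposition, we can choose disjoint subsets $\cP_b,\cP_r\subset\cP$ whose addition restores (\ref{small}) over $F$. Assign $\cP_b$ to $b_1$ and $\cP_r$ to $r$. Part b) gives $t\in F$ with exactly one further place $\fp_r$ of type $r$, and exactly one further place $\fp_i$ of type $b$ for each $b_i$. At the poles of $t$ outside $S$, the reduction is that of the fibre $s_0$, so it is good.

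\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $C=C_t$. It is everywhere locally soluble over $F$. Let $E$ be its Jacobian. An element of $\Sel$ with even order at $\fp_r$ lies in $V$, and similarly for $\Sel'$. Thus
$$\dim\Sel\le1+\dim V,\qquad\dim\Sel'\le2-\varepsilon+\dim W'.$$

The elements of $U$ are squares at $\fp_r$, and $D$ is a square at the $\fp_i$, by (\ref{const}). Each $\beta'$ is a square at $\fp_r$, by Hilbert reciprocity for $(\beta',r(t))$. Indeed, $\beta'$ is a square above $S_0$ and at the other places of type $r$, while $r$ is congruent to $a^2$ at the prime factors of $\beta'$. Similarly, $\beta$ is a square at each $\fp_i$. Here one uses that $d_1$ and $d_2$ are squares modulo $p_j$, because the binary forms $q_i$ have the rational zero $\Pi_j$ there. Therefore $W'\subset\Sel'$. If $D\in\Sel_0$, then also $D,\beta\in\Sel$.

We compute the pairings by Fact~\ref{facts}.c) and $(*)$. Above a place of $S$, the contribution is $n$ times the one over $\Q$, hence equal to it. So the pairing on $U$ is that of the fibre $s_0$, and the $\beta'$, if present, pair perfectly with $U$. In both cases, $W'$ is nondegenerate. This gives $\dim\Sel'_\circ\le2-\varepsilon$.

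If $D\notin\Sel_0$, then $\dim\Sel\le1+\varepsilon$. If $D\in\Sel_0$, then $\dim\Sel\le3+\varepsilon$, and (\ref{BM}) and (\ref{beta}) give
\begin{equation}\label{final}
\langle D,\beta\rangle\neq0,\qquad\langle C,D\rangle=\langle C,\beta\rangle=0 .
\end{equation}
In either case, $\dim\Sel_\circ\le1+\varepsilon$. Hence $\dim\Sel_\circ+\dim\Sel'_\circ\le3$.

The two conditions of Lemma~\ref{two} persist in unramified extensions of odd degree. In particular, $E[3]$ is irreducible. The inertia group at $\fp_r$ contains a transvection, so the image of Galois contains $\SL_2(\F_3)$. An elliptic curve over a totally real field whose $3$-torsion is absolutely irreducible over $F(\zeta_3)$ is modular \cite[Theorem 3]{FLS}. Thus Theorem~\ref{conv} applies to $E$.

It shows that the $2$-Selmer group of $E$ and the group $E(F)$ have the same image in $\Sel'$. So $\Sha(E)[2]$ is the image of $\Sel$. It also shows that this image is $\Sel/\Sel_\circ$. Hence the pairing on $\Sha(E)[2]$ is nondegenerate. There is then no element of order four, and
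$$\Sha(E)[2^\infty]=\Sel/\Sel_\circ .$$
This group has even dimension, and $r\in\Sel_\circ$. So it is zero if $D\notin\Sel_0$, and it is generated by $D$ and $\beta$ otherwise. By (\ref{final}), the class of $C$ is zero.

Thus $X(F)\neq\emptyset$. Since $[F:\Q]$ is odd, the theorems of Amer--Brumer \cite{Br} and Springer give $X(\Q)\neq\emptyset$. The density of $X(\Q)$ in $X(\A_\Q)^{\Br}$ now follows from \cite[Theorem 0.1]{SSk}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The first assertion is contained in Lemma~\ref{normal}. If the generator works at a place, then the local point there can be chosen so that the sum of the invariants vanishes. Otherwise, this sum is the same for all adelic points. Now apply Theorem~\ref{main}.
\end{proof}

\end{document}
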